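\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\bx}{\mathbf x}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\fm}{\mathfrak m}
\newcommand{\uO}{\underline\Omega}
\newcommand{\od}{\mathrm{odd}}
\newcommand{\ev}{\mathrm{ev}}
\allowdisplaybreaks

\title[Blow-up for 2D Euler--Maxwell]{On finite-time blow-up for the 2D incompressible Euler--Maxwell system with smooth forcing}
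\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we prove that smooth solutions of the two-dimensional incompressible Euler--Maxwell system with Ohm's law can blow up in finite time. The initial velocity is smooth and compactly supported, and the initial electromagnetic field is zero. The system is driven by a body force and an applied current which are $C^\infty$ up to and including the singular time, and which are arbitrarily small in any given $C^k$ norm. Both the maximal speed and the enstrophy tend to infinity. The result holds for a transverse magnetic field, where global well-posedness is known if the speed of light is large compared with the data, and also for a planar magnetic field. The singularity is a vortex that travels at the speed of light, amplifies a sequence of electromagnetic beams, and is spun up by them.
\end{abstract}
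\maketitle

\section{Introduction.}

In this paper, we study an incompressible conducting fluid in the plane, with the displacement current kept in Amp\`ere's law. Taken separately, the 2D Euler equations \cite{Yud} and Maxwell's equations keep smooth solutions smooth, with or without smooth sources. The coupled system is globally regular when the fluid is viscous \cite{Ma,AG}. We ask whether this remains true without viscosity.

Our starting point is the work of Raees and Zhao \cite{RZ} on the Navier--Stokes--Maxwell system with a transverse magnetic field, in a thin strip and at vanishing viscosity. They studied the hydrostatic limit in the Gevrey-2 class. They also found that the magnetic equation $\partial_t^2h+\partial_th-\partial_y^2h+V(y)\partial_xh=0$, with $V$ the Poiseuille flow, has modes of frequency $k$ with growth rate of order $\sqrt{|k|}$. In that equation the horizontal speed of light is zero, and the growth occurs because the conductor overtakes the waves. We show that this amplification, once the waves act back on an inviscid fluid, can produce a singularity in the full nonlinear system.

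\subsection{Euler--Maxwell with 2D restriction.}
For fields depending on $t$ and $X=(X_1,X_2)\in\R^2$, with $u=(u_1,u_2,0)$, we consider
\begin{equation}\label{EM}
\begin{cases}
\partial_tu+u\cdot\nabla u+\nabla P=J\times B+f&\text{momentum balance,}\\
\partial_tE-\curl B=-J+g&\text{Amp\`ere's law,}\\
\partial_tB+\curl E=0&\text{Faraday's law,}\\
J=E+\mathbb P(u\times B)&\text{Ohm's law,}\\
\dv u=\dv E=\dv B=0.
\end{cases}
\end{equation}
Here $\mathbb P$ is the Leray projector, $f$ is a body force, and $g$ is a divergence-free applied current. This form of Ohm's law is compatible with $\dv E=0$ and is derived from kinetic theory in \cite{AS}. The speed of light and the conductivity have been set to $1$ by rescaling $t$, $X$ and the fields.

Write $D_t=\partial_t+u\cdot\nabla$, $\Box=\partial_t^2-\Delta$, $X^\perp=(-X_2,X_1)$, $\nabla^\perp=(-\partial_2,\partial_1)$ and $\omega=\partial_1u_2-\partial_2u_1$. There are two invariant structures.

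\smallskip
\noindent\textbf{(N)} \emph{Transverse magnetic field, or normal structure.} Here $B=(0,0,b)$, while $E$, $g$ and $J=\nabla^\perp\chi$ are planar. Then $J\times B=b\nabla\chi$, and \eqref{EM} becomes
\begin{equation}\label{N}
D_t\omega=\nabla^\perp b\cdot\nabla\chi+\curl f,\qquad \Delta\chi+D_tb=0,\qquad(\Box+D_t)b=-\curl g.
\end{equation}

\noindent\textbf{(P)} \emph{Planar magnetic field.} Here $B=\curl(0,0,\Phi)$, $E=(0,0,-\partial_t\Phi)$ and $g=(0,0,g_3)$. The field $u\times B$ is divergence-free, so Ohm's law takes its classical form $J=E+u\times B$, and
\begin{equation}\label{P}
J\times B=-(D_t\Phi)\nabla\Phi,\qquad(\Box+D_t)\Phi=-g_3.
\end{equation}

\subsection{Main results.}
The closest earlier work is that of Ars\'enio and Houamed \cite{AH}. They proved global well-posedness of the unforced system \eqref{EM} with the structure (N), provided that the speed of light exceeds a threshold depending on the data. Their solutions stay bounded in $H^1$. They left the remaining range of parameters open, and expressed the hope that solutions could be constructed there by other methods. Houamed proved ill-posedness in the Yudovich class when the structure (N) fails \cite{H1}, and norm inflation at low regularity in the presence of charge \cite{H2}. These results do not decide whether smooth solutions stay smooth.

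Singularities with regular forcing, built from an infinite cascade of amplified perturbations, originate in the program of C\'ordoba and Mart\'inez-Zoroa; see \cite{CM}. Forces that are smooth in space and time were obtained for the porous media equation in \cite{ABC1}, and for the Boussinesq system, with a force in each equation, in \cite{AB}. For unforced singularities of the 3D Euler and porous media equations, see \cite{OA,Zh1,Zh2,ABC2}. We take from \cite{CM} the general plan of amplifying flat perturbations and solving each stage to increasing order. The amplified objects and their effect on the flow are different here.

\subsubsection{Notation and conventions.}
We write $H^\infty=\bigcap_kH^k(\R^2)$. Norms in $C^k$ include time derivatives. We fix an even cutoff $\eta\in C_c^\infty((-2,2))$ with $0\le\eta\le1$ and $\eta=1$ on $[-1,1]$. A radial function is regarded both as a function on $\R^2$ and as a function of the radius $r$. The average of $F$ over circles centered at the origin is $\langle F\rangle$. Finally, $O(R^\infty)$ means $O(R^j)$ for every $j$ as $R\to0$.

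\subsubsection{Statements of the theorems.}

\begin{theorem}[Finite-time blow-up]\label{main}
Fix either of the structures \textup{(N)} and \textup{(P)}, an integer $k\ge0$, and $\epsilon_0>0$. There exist $T\in(0,1)$, a divergence-free $u_{\rm in}\in C_c^\infty(\R^2)$, and forces
\[
f,g\in C^\infty([0,T];H^\infty),\qquad \dv g=0,\qquad\|f\|_{C^k}+\|g\|_{C^k}\le\epsilon_0,
\]
such that \eqref{EM} has a solution $(u,E,B)\in C^\infty([0,T);H^\infty)$ with this structure and with initial data $(u_{\rm in},0,0)$, for which
\begin{equation}\label{blow}
\lim_{t\uparrow T}\|u(t)\|_{L^\infty}=\lim_{t\uparrow T}\|\omega(t)\|_{L^2}=\infty.
\end{equation}
The fields $u$, $B$ and $f$ are supported in a fixed compact set. In case \textup{(P)}, so are $E$ and $g$.
\end{theorem}

\begin{corollary}[No global solution, and no bound uniform in the viscosity]\label{cor}
With these data and forces, \eqref{EM} has no weak solution with $(u,E,B)\in L^\infty(0,T;H^1)$. If $(u^\nu,E^\nu,B^\nu)\in L^\infty(0,T;H^1)$ solve the Navier--Stokes--Maxwell system obtained by adding $\nu\Delta u$ to the right side of the momentum equation, then $\|u^\nu\|_{L^\infty(0,T;H^1)}\to\infty$ as $\nu\to0$.
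\end{corollary}

\begin{remark}
To our knowledge, this is the first finite-time singularity for the 2D incompressible Euler--Maxwell system. It shows that no argument which tolerates small smooth forces can remove the restriction on the data in \cite{AH}. We use both $f$ and $g$, and we do not settle the unforced problem. The flow is faster than light in part of the plane, so the theorem describes a breakdown of the nonrelativistic model \eqref{EM}.
\end{remark}

\begin{remark}
A uniform transverse field, such as the background $(0,0,1)$ in \cite{RZ}, does not prevent the singularity. In case (N) one may add any constant to $b$, because $u\times e_3$ and $J\times e_3$ are gradients.
\end{remark}

Let us describe the mechanism informally. A high-frequency wave moving in the direction $e_1$, with intensity $I$, satisfies $(\partial_t+\partial_1)I\approx(u_1-1)I$ and exerts the mean force $-(u_1-1)Ie_1$. Thus a fast vortex that travels at the speed of light amplifies any wave that stays in its forward-moving half. Amplification by a moving conductor goes back to Zel'dovich \cite{Ze}. Yu \cite{Yu} recently used a prescribed velocity concentrated on a light ray to show a lack of weak stability for the Maxwell--Ohm equations.

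The difficulty is that an amplified wave exerts a drag, whereas we need the fluid to accelerate. To turn drag into thrust, we move the vortex at speed $1+\delta$ through a thin beam which passes slightly to one side of its center. The beam then meets the swirl almost at a right angle. Its drag is a torque in the direction of rotation, as long as the angular velocity times the offset is less than $\delta$. As in a vertical-axis wind turbine, the swirl can become much faster than the relative speed $\delta$. The faster vortex then amplifies the later beams.

Two features make this possible with smooth forces. Each beam is focused at the center of the vortex, so that far from the center it is wide and its mean force is smooth. Also, the path of the vortex keeps $u_1>1$ on each beam at all times, so that the oscillating part of the Lorentz force never resonates with the fluid.

Section \ref{s2} reduces the theorem to one step of this cascade. Sections \ref{s3} and \ref{s4} carry out that step.

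\section{Blow-up in finite time}\label{s2}

In this section, we prove Theorem \ref{main} and Corollary \ref{cor}, assuming Proposition \ref{step} below.

\subsection{The path of the vortex.}
A \emph{schedule} is a sequence $R_n=e^{-\Lambda_n}$, $n\ge0$, with $\Lambda_0$ larger than a suitable absolute constant and $\Lambda_{n+1}\ge\Lambda_n+\Lambda_n^{3/4}$. Set
\[
\tau_n=\Lambda_n^{-1},\qquad D_n=e^{-\sqrt{\Lambda_n}},\qquad A_n=D_n^3,\qquad t_0=0,\qquad t_{n+1}=t_n+10\tau_n.
\]
Then $T=\lim t_n<1$ and $D_{n+1}\le D_n/100$. Fix smooth functions on $\R$ such that:
\begin{itemize}
\item $\alpha_1=-2$ on $(-\infty,-3]$, $\alpha_1(s)=s$ on $[-1,1]$, $\alpha_1=2$ on $[4,\infty)$, and $\alpha_1'>0$ on $(-3,4)$;
\item $\alpha_2$ is nondecreasing, $\alpha_2=0$ on $(-\infty,1]$, and $\alpha_2=1$ on $[2,\infty)$;
\item $0\le\alpha_3\le2$, $\alpha_3=1$ on $(-\infty,-2]$, $\alpha_3=0$ on $[-1,2]$, and $\alpha_3=2$ on $[3,\infty)$.
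\end{itemize}
The center of the vortex is $\Gamma(t)=te_1+Z(t)$, where for $t\in[t_n,t_{n+1}]$
\begin{equation}\label{path}
Z(t)=Z^{(n)}+\big(A_n\alpha_1(s)+D_n\alpha_2(s),\,A_n\alpha_3(s)\big),\qquad s=\frac{t-t_n}{\tau_n}-5.
\end{equation}
The constants $Z^{(n)}$ make $Z$ continuous, with $Z^{(0)}=0$. On this interval $|\partial_t^jZ|\le C_jD_n\Lambda_n^j$ for $j\ge1$. Hence $Z\in C^\infty([0,T])$, and each of its derivatives tends to zero as $\Lambda_0\to\infty$, uniformly over schedules. Moreover $\dot Z_1\ge0$, and
\begin{equation}\label{later}
Z(t)-Z^{(n)}\in[D_n+2A_n,\tfrac32D_n]\times[A_n,3A_n]\qquad\text{for }t\ge t_{n+1}-\tau_n.
\end{equation}

For a radial function $\Omega$, the angular velocity, put
\[
U[\Omega](t,X)=\dot\Gamma(t)+\Omega(X-\Gamma(t))\,(X-\Gamma(t))^\perp .
\]
If $\Omega$ also depends on $t$, then
\begin{equation}\label{radialflow}
\partial_tU[\Omega]+U[\Omega]\cdot\nabla U[\Omega]=(\partial_t\Omega)\,(X-\Gamma)^\perp+\text{a gradient}.
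\end{equation}

\subsection{One step of the cascade.}
Let $r_*=10^{-12}$ and $\uO(r)=r^{-1}\log^6(1/r)$, which decreases on $(0,1)$. Given $R=e^{-\Lambda}$ and an integer $q\ge3$, set $h=R^{1/q}$. A radial $\Omega\in C_c^\infty(\{r<1\})$ is \emph{$(R,q)$-admissible} if, for $r\le r_*$,
\begin{align}
\Omega&\ge(1+\Lambda^{-1})\,\uO\big(\max(r,Rh^{-2})\big),\label{A1}\\
\Omega&\le\min\big(R^{-1},\,h^{-4}r^{-1},\,r^{-2}\big),\label{A2}\\
|\nabla^j\log\Omega|&\le M_j\big[(r+R)\max(h,r+R)\big]^{-j}\qquad(j\ge1).\label{A3}
\end{align}
The $M_j$ are absolute constants. We take them at least twice the constants $M_j'$ of Lemma \ref{smooth}, and large enough that
\begin{equation}\label{initial}
4\,\eta(r/r_*)\,\uO\big((r^2+R^2h^{-4})^{1/2}\big)
\end{equation}
is admissible when $R$ is small in terms of $q$. The conditions get weaker as $h$ decreases. Thus an $(R,q+1)$-admissible profile is $(R,q)$-admissible.

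To treat both structures together, let $\Delta_\lambda=\Delta$ in case (N) and $\Delta_\lambda=-\lambda^2$ in case (P).

\begin{proposition}[Spin-up]\label{step}
For every $N\ge10$ there is $q_N$, and for every $q\ge q_N$ there is $R_*(N,q)>0$, with the following property. Take any schedule, an index $n$ with $R_n\le R_*(N,q)$, and an $(R_n,q)$-admissible profile $\Omega^-$. Then there exist $\lambda\ge1$, an $(R_n^{1+2/q},q+1)$-admissible profile $\Omega^+$, and smooth $\Omega,V,b,\chi,f$ on $[t_n,T]\times\R^2$ such that:
\begin{enumerate}
\item[(i)] $\Omega$ is radial. It equals $\Omega^-$ for $t$ near $t_n$, and equals $\Omega^+$ for $t$ near $t_{n+1}$ and afterwards. At all times $\Omega=\Omega^-$ for $r\ge A_n/8$.
\item[(ii)] $V,b,\chi,f$ vanish for $t$ near $t_n$ and are supported in $|X-\Gamma|\le2D_n$. In $|X-\Gamma|\le D_n$, the functions $V,b,\chi$ vanish for $t\ge t_{n+1}-\tau_n$, and $f$ vanishes for $t\ge t_{n+1}$. Also $\dv V=0$, $|V|\le1$ and $\int b\,dX=0$.
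\item[(iii)] With $u=U[\Omega]+V$, we have $D_t\omega=\nabla^\perp b\cdot\nabla\chi+\curl f$ and
\begin{gather*}
\|f\|_{C^N}\le R_n^{1/4},\qquad\|b\|_{C^N}\le R_n^{-3N},\\
\|(\Box+D_t)b\|_{C^N}+\|\Delta_\lambda\chi+D_tb\|_{C^N}\le R_n^{10N}.
\end{gather*}
\end{enumerate}
\end{proposition}

\subsection{The iteration.}
We may assume that $q_N$ is strictly increasing. For $q\ge q_{k+10}$, let $N(q)$ be the largest $N$ with $q_N\le q$, and choose $\bar R(q)\le\min(R_*(N(q),q),e^{-q^4})$. Start from $q(0)=q_{k+10}$ and a small $R_0\le\bar R(q(0))$. Define
\[
R_{n+1}=R_n^{1+2/q(n)},\qquad
q(n+1)=\begin{cases}q(n)+1&\text{if }R_{n+1}\le\bar R(q(n)+1),\\ q(n)&\text{otherwise.}\end{cases}
\]
Then $R_n\le\bar R(q(n))$ for all $n$. In particular $\Lambda_n\ge q(n)^4$, so $(R_n)$ is a schedule. The numbers $N_n=N(q(n))\ge k+10$ are nondecreasing and tend to infinity. We take $\bar R(q)$ so small that the factors of the form $C(N_n)D_n^{-C(N_n)}$ arising below are at most $R_n^{-1}$.

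The path $\Gamma$ is now fixed. Starting from \eqref{initial}, apply Proposition \ref{step} for $n=0,1,2,\dots$, each time to the preceding output profile. Label the results by $n$, and extend $V_n,b_n,\chi_n,f_n$ by zero to $t\le t_n$. For a large $L$, define
\[
u=U[\Omega_n]+\sum_{i\le n}V_i+(u^L-\dot\Gamma)\quad\text{on }[t_n,t_{n+1}],\qquad u^L=\nabla^\perp\big(\eta(|X|/L)\,\dot\Gamma\cdot X^\perp\big).
\]
This field is smooth for $t<T$, divergence-free and supported in $|X|\le2L$. The last term vanishes for $|X|\le L$. The force $f^L=\partial_tu^L+u^L\cdot\nabla u^L$ is smooth on $[0,T]\times\R^2$, and $\|f^L\|_{C^k}\le C_k(L^{-1}+\|\ddot Z\|_{C^k})$.

For $t\ge t_{n+1}$, the functions $V_n,b_n,\chi_n,f_n$ are supported in $D_n\le|X-\Gamma|\le2D_n$, while later steps act only in $|X-\Gamma|\le D_n/50$. Different steps therefore do not interact. The estimates in (iii) hold with the velocity $u$, and
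\begin{equation}\label{sumvort}
D_t\omega=\curl\Big(\sum_nb_n\nabla\chi_n+f^L+\sum_nf_n\Big).
\end{equation}
Each $f_n$ is smooth up to $t=T$ and $N_n\to\infty$. Hence $\sum f_n$ converges in $C^\infty([0,T]\times\R^2)$, and its $C^k$ norm tends to zero with $R_0$. The same reasoning applies to the other series below.

For $t\ge t_n$, the profile at radius $A_n$ no longer changes. By \eqref{A1} and $|\sum V_i|\le1$, the mean tangential velocity on the circle $|X-\Gamma|=A_n$ is at least $\log^6(1/A_n)-1$. This mean is at most $\|u\|_{L^\infty}$. By Stokes' theorem and the Cauchy--Schwarz inequality, it is also at most $\|\omega\|_{L^2}/(2\sqrt\pi)$. This proves \eqref{blow}.

\subsection{Conclusion.}
\begin{proof}[Proof of Theorem \ref{main}]
It remains to define the electromagnetic field. Put $\cR_n=\Delta_{\lambda_n}\chi_n+D_tb_n$.

\emph{Case \textup{(P)}.} Set
\[
\Phi=\sum_n\frac{b_n}{\lambda_n},\qquad g_3=-\sum_n\frac{(\Box+D_t)b_n}{\lambda_n},\qquad f=f^L+\sum_n\big(f_n+\lambda_n^{-2}\cR_n\nabla b_n\big).
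\]
By (iii), the last two series converge in $C^\infty([0,T]\times\R^2)$. We have
\[
-(D_t\Phi)\nabla\Phi=\sum_n\big(b_n\nabla\chi_n-\nabla(b_n\chi_n)-\lambda_n^{-2}\cR_n\nabla b_n\big).
\]
Thus \eqref{P} and \eqref{sumvort} give \eqref{EM}.

\emph{Case \textup{(N)}.} The second equation in \eqref{N} has no source, so we must remove $\cR_n$ exactly. It has mean zero, so its Newtonian potential $\pi_n=\Delta^{-1}\cR_n$ satisfies $\nabla\pi_n\in C^\infty([0,T];H^\infty)$ and $\|\pi_n\|_{C^{N_n}}\le CR_n^{10N_n}$. We cut it off near the later beams by setting
\[
\zeta_n=\alpha_2\Big(2+\frac{t-t_{n+1}}{\tau_n}\Big)\,\eta\Big(\frac{8|X-\Gamma|}{D_n}\Big),\qquad\chi_n'=-(1-\zeta_n)\pi_n.
\]
By (ii), $\pi_n$ is harmonic on the support of $\zeta_n$. Hence $\Delta(\zeta_n\pi_n)$ is supported in the set where $t\ge t_{n+1}-\tau_n$ and $D_n/8\le|X-\Gamma|\le D_n/4$. There $u=U[\Omega_n^-]$, whose flow rotates each circle about $\Gamma$. The solution of
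\[
D_tb_n'=-\Delta(\zeta_n\pi_n),\qquad b_n'|_{t=0}=0,
\]
is therefore supported in the same set, and has mean zero. By \eqref{A2} and \eqref{A3}, the derivatives of order $j$ of this flow are at most $C_jD_n^{-C_j}$. It follows that $\chi_n'$, $b_n'$ and $(\Box+D_t)b_n'$ are smooth up to $t=T$, with $C^{N_n-4}$ norms at most $R_n^{9N_n}$.

Set $b=\sum(b_n+b_n')$ and $\chi=\sum(\chi_n+\chi_n')$; these sums are finite for $t<T$. Then $\Delta\chi+D_tb=0$. The supports give
\[
b\nabla\chi=\sum_nb_n\nabla\chi_n+f',\qquad f'=\sum_n\Big(\sum_{i\le n}(b_i+b_i')\Big)\nabla\chi_n' .
\]
The inner sum has $C^j$ norm at most $C_j+2(n+1)R_n^{-3N_n}$. Here $C_j$ accounts for the finitely many $i$ with $N_i<j+4$, and is zero for $j\le k$. So the series for $f'$ converges in $C^\infty([0,T]\times\R^2)$. Define
\begin{gather*}
J=\nabla^\perp\chi,\qquad E=J-\mathbb P(u\times B),\\
f=f^L+\sum_nf_n-f',\qquad g=-\nabla^\perp\Delta^{-1}(\Box+D_t)b.
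\end{gather*}
The function $(\Box+D_t)b$ is smooth up to $t=T$, compactly supported and of mean zero. Hence $g\in C^\infty([0,T];H^\infty)$. Now \eqref{N} holds, and it implies \eqref{EM}, because an $L^2$ field with zero divergence and zero curl vanishes.

In both cases $\|f\|_{C^k}+\|g\|_{C^k}\le\epsilon_0$ if $L$ is large and $R_0$ is small.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Take a solution in $L^\infty(0,T;H^1)$ with viscosity $\nu\ge0$, and let primes denote its difference from the solution above. Its regularity justifies the energy estimate
\[
\frac12\frac d{dt}\|(u',E',B')\|_{L^2}^2+\|J'\|_{L^2}^2\le\int\Big[(J\times B'-u'\cdot\nabla u)\cdot u'+J'\cdot(u\times B')+\frac\nu4|\nabla u|^2\Big]dX.
\]
By Gr\"onwall's lemma, $\|u'\|_{L^\infty(0,T_1;L^2)}^2\le C(T_1)\nu$ for every $T_1<T$. Both claims follow from \eqref{blow} and weak lower semicontinuity.
\end{proof}

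\section{The linear systems around a moving vortex}\label{s3}

In this section, we solve the two main linear problems needed for Proposition \ref{step}. We fix $N,q,n$ and omit the index $n$. The number $R$ is always small in terms of $N$ and $q$. We translate $t$ and $X$ so that $s=t/\tau$ and $Z^{(n)}=0$ in \eqref{path}, keeping $\Gamma=te_1+Z$. The time interval is then written $[-5\tau,T]$.

\subsection{The re-scaled variables and the function classes.}
Set
\begin{equation}\label{param}
\begin{gathered}
h=R^{1/q},\qquad p=Rh^2,\qquad\eps=R^{1/(40(N+1))},\qquad\delta=A/\tau,\\
r_0=\eps^8,\qquad z=p/\eps,\qquad\lambda=(\delta\eps p)^{-1}.
\end{gathered}
\end{equation}
For large $q$ we have $p\ll z\ll r_0\ll\eps\ll h\ll A\le\delta\ll1$ and $\lambda\le R^{-2}$. The beam will have frequency $\lambda$, width $p$ at its focus, and opening angle $\eps$ in the coordinates
\[
\bx=(x,y)=(X_1-(1+\delta)t,\,X_2).
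\]
We write $r=|\bx|$ and $\xi=X_1-t=x+\delta t$. For $|t|\le\tau$, the center of the vortex is $\bx=0$. From now on $\partial_t$ is taken at fixed $\bx$. With $v=u-(1+\delta)e_1$ and $\gamma=2\delta+\delta^2$,
\[
D_t=\partial_t+v\cdot\nabla,\qquad\Box=\partial_t^2-2(1+\delta)\partial_t\partial_x+\gamma\partial_x^2-\partial_y^2 .
\]
Introduce
\[
\varrho=(p^2+r^2)^{1/2},\quad w=(p^2+\eps^2r^2)^{1/2},\quad w_0=(p^2+\eps^2x^2)^{1/2},\quad Y=y/w_0,\quad S=\bx\cdot\nabla,
\]
the cutoffs $\eta_0=\eta(r/r_0)$ and $\eta_z=\eta(r/z)$, and the beam and core regions
\[
\cB=\{|\xi|\le A/4,\ |Y|\le h^{-1/2}\},\qquad\cC=\{|t|\le\tau/2,\ r\le2r_0\}.
\]
On $\cB$ we have $w\approx w_0\le2\eps$ and $|y|\le A/4$. Also $\cB\cap\{r\le2r_0\}\subset\cC$.

A function $F$ is \emph{tame} on a set if, for every $\iota>0$ and every product $\cD$, possibly empty, of the vector fields
\begin{equation}\label{fields}
\partial_t,\qquad hS,\qquad w\partial_x,\qquad w\partial_y,
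\end{equation}
we have $|\cD F|\le CR^{-\iota}$ there. The constant may depend on $\iota,\cD,N,q$, but not on the schedule or on $\Omega^-$. It is equivalent to bound all $w^l|\nabla^l(hS)^j\partial_t^iF|$ in this way. Tame functions form an algebra. It contains the constants $\Lambda,A^{-1},\delta^{-1}$, the functions $\log w$ and $\log\varrho$, and every uniformly bounded positive function whose logarithm is tame. In particular $p/w$, $w/\varrho$ and $\eps\varrho/w$ are tame. On $\cB$, so are $\log w_0$, $w_0/\eps$, $\eps x/w_0$ and $h^{1/2}Y$.

We write $F\in\cO^m$ if $\eps^{-m}h^dF$ is tame for some exponent $d\ge0$ that depends only on $N$. Likewise, $F\preceq G$ means that $|F|\le C_\iota R^{-\iota}h^{-d}G$ for all $\iota>0$. \emph{The exponent $d$ never depends on $q$ or on the number of derivatives.} The number of operations in the construction depends only on $N$, so only finitely many exponents occur. We choose $q_N$ so that
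\begin{equation}\label{qN}
\eps\le h^{d+10}\quad\text{for all of them.}
\end{equation}
Each function of class $\cO^1$ that we meet is then $h^{10}$ times a tame function.

Note that $p,\lambda^{-1}\in\cO^{40}$. Since $(\lambda w)^{-1}=\delta\eps p/w$, the operator $\lambda^{-1}\nabla$ maps $\cO^m$ into $\cO^{m+1}$. Since $w\le h(r+R)$, condition \eqref{A3} shows that $\log\Omega^-(\bx)$ is tame on $\{r\le r_*\}$.

\subsection{Control on the amplification.}
For $|\xi|\le A/4$, define the growth rate and the amplification factor
\[
\kappa(t,\xi)=\dot Z_1+Z_2\,\Omega^-\big((\xi,0)-Z\big),\qquad K(t,\xi)=\exp\Big(\frac12\int_{\xi/\delta}^t\kappa(t',\xi)\,dt'\Big).
\]
Call a time-dependent radial profile $\Omega$ \emph{regular} if the following conditions hold. It equals $\Omega^-$ for $t\le-\tau/2$, its time derivative is supported in $\cC$, and on $\{r\le r_*\}$
\begin{equation}\label{regular}
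\log\Omega\text{ is tame},\qquad\tfrac12\Omega^-\le\Omega\le\min(2h/p,\,4h^{-4}/r).
\end{equation}
By \eqref{A1} and \eqref{qN}, on that set $\varrho\Omega$ and $(\varrho\Omega)^{-1}$ are in $\cO^0$, and $h^{-1}w\Omega$ is tame. For a regular profile we write
\[
\bar v=U[\Omega]-(1+\delta)e_1,\qquad\bar D_t=\partial_t+\bar v\cdot\nabla,\qquad\mu=\delta+\bar v_1.
\]
Thus $\mu$ is the excess of the horizontal velocity over the speed of light.

\begin{lemma}\label{gain}
On $\cB$, the functions $\kappa$ and $\log K$ are tame. We have $K\le C$, and $K\le e^{-\Lambda^2}$ for $t\le-4\tau$. If $\Omega$ is regular, then on $\cB$ the functions $\mu$ and $1/\mu$ are tame, $\bar v\in\cO^0$, and $\varrho(\mu-\kappa)\in\cO^1$.
\end{lemma}

\begin{proof}
For $|t|\le\tau$ we have $\kappa=\delta$. For $|t|\ge\tau$, the points of $\cB$ lie at distance between $A/2$ and $2D$ from the center of the vortex. There $\Omega=\Omega^-\ge1$, and $|\nabla^j\Omega^-|\le C_jA^{-2j-2}$ by \eqref{A2} and \eqref{A3}. Hence $\kappa$ and $\log K$ are tame, and so is $\bar v$ for $|t|\ge\tau$.

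We have $\kappa\ge c_0A$ for an absolute $c_0>0$. Indeed, both terms of $\kappa$ are nonnegative, $\dot Z_1\ge c_0\delta$ on $[-2\tau,3\tau]$, and $Z_2\ge A$ at all other times. For $t\ge-\tau$, either $Z_2=0$ or the distance to the center is at least $D$. So $\kappa\le CD\Lambda+3AD^{-2}\le1$ there, which gives $K\le C$. On $[-4\tau,-3\tau]$ we have $Z=(-2A,A)$, and \eqref{A1} gives $\kappa\ge A\,\uO(3A)\ge2\Lambda^3$. As $\tau=1/\Lambda$, we get $K\le e^{-\Lambda^2}$ for $t\le-4\tau$.

For $|t|\ge\tau$, the difference $\mu-\kappa$ is $y$ times a tame function. For $|t|\le\tau$, we have $\bar v=\Omega\bx^\perp$ and $\mu-\kappa=-\Omega y=-(w_0\Omega)Y$. Since $y\in\cO^1$ on $\cB$, in both cases $\varrho(\mu-\kappa)\in\cO^1$ and $h^{-1/2}(\mu-\kappa)$ is tame. Therefore $\mu$ is tame and $\mu\ge c_0A/2$, so $1/\mu$ is tame.
\end{proof}

\subsection{Control on the beam.}
The construction here is a variant of the classical Gaussian beams \cite{Ra} and of the lens transform. On $\cB$ define the phase
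\[
\varphi=\lambda\xi+\phi,\qquad\phi=\lambda\delta\,x\,G(\eps Y),\qquad G(\zeta)=-\frac{\zeta^2}{1+\sqrt{1-\gamma\zeta^2}} .
\]
With $c=\eps x/w_0$ and $\zeta=\eps Y$, we have $\phi_y=\lambda\delta cG'$ and $\phi_x=\lambda\delta(G-c^2\zeta G')$. Hence
\begin{equation}\label{phase}
\phi_x\in\lambda\cO^2,\qquad\phi_y=-\lambda\delta\frac{w_0'}{w_0}\,y\,(1+\cO^2)\in\lambda\cO^1,\qquad\phi_{yy}=-\lambda\delta\frac{w_0'}{w_0}(1+\cO^2).
\end{equation}
The error in the eikonal equation is $\mathcal E=\phi_y^2-2\lambda\delta\phi_x-\gamma\phi_x^2$. It is a polynomial in $c^2$. It vanishes at $c^2=1$, because $G'^2=2(G-\zeta G')+\gamma(G-\zeta G')^2$. Expanding in $\zeta$ and using $1-c^2=p^2/w_0^2$, we get
\begin{equation}\label{eikonal}
\mathcal E=(\lambda\delta)^2(1-c^2)\zeta^2(1+\cO^2)=w_0^{-2}Y^2(1+\cO^2).
\end{equation}

Let $\cA^m$ be the set of smooth amplitudes $a$ supported in $\cB$ such that
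\[
Y^l\,(w/p)^{1/2}K^{-1}a\in\cO^m\quad\text{for all }l\ge0,\text{ with a common exponent }d.
\]
Let $\cW^m$ be the set of real finite sums $\sum_{\ell\ne0}a_\ell e^{i\ell\varphi}$ with $a_\ell\in\cA^m$ and $|\ell|$ bounded in terms of $N$. The subscripts ``odd'' and ``ev'' restrict the parity of $\ell$. By \eqref{phase} and Lemma \ref{gain}, for $a\in\cA^m$,
\begin{equation}\label{fast}
\begin{aligned}
\lambda^{-1}\nabla(ae^{i\ell\varphi})&\in(i\ell a\,e_1+\cA^{m+1})e^{i\ell\varphi},\\
\lambda^{-1}\bar D_t(ae^{i\ell\varphi})&\in(i\ell\mu a+\cA^{m+1})e^{i\ell\varphi}.
\end{aligned}
\end{equation}
The identity $\varrho^2\partial_x=x(S-y\partial_y)+(y^2+p^2)\partial_x$ shows that $\varrho\partial_x$ preserves $\cA^m$, and also $\cO^m$ on $\cB$.

Let $\partial_\parallel=\partial_x+(w_0'/w_0)y\partial_y$ be the $x$-derivative at fixed $Y$. We have
\[
w_0\partial_y=\partial_Y,\qquad S=x\partial_\parallel+(1-c^2)Y\partial_Y,\qquad w_0\partial_x=\frac p{w_0}\,p\partial_\parallel+\eps c\,(x\partial_\parallel-Y\partial_Y).
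\]
So the fields \eqref{fields} and the fields $\partial_t,hx\partial_\parallel,p\partial_\parallel,\partial_Y$ express each other, with coefficients of at most linear growth in $Y$. A function $a$ supported in $\cB$ therefore lies in $\cA^m$ if and only if $\tilde a=(w_0/p)^{1/2}K^{-1}a$ satisfies
\begin{equation}\label{schw}
Y^l\,\partial_Y^{l'}\partial_t^i\partial_\parallel^j\,\tilde a\preceq\eps^m(p+h|x|)^{-j}\qquad\text{for all }l,l',i,j.
\end{equation}
Finally, put $H_\ell=\ell^2Y^2-\partial_Y^2$, $\sigma=\arctan(x/z)$, and
\[
\mathcal I_\ell\tilde a=\eta(2h^{1/2}Y)\,K\,(p/w_0)^{1/2}\,e^{i\sigma H_\ell/(2\ell)}\,\tilde a.
\]

\begin{lemma}[Wave equation]\label{wave}
Let $\Omega$ be regular and $\ell\ne0$. For every $F\in\cA^m$ there is $a\in\cA^m$ with
\begin{equation}\label{waveeq}
\lambda^{-1}\varrho\,(\Box+\bar D_t)(ae^{i\ell\varphi})\in(F+\cA^{m+1})e^{i\ell\varphi}.
\end{equation}
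For $F=0$, one may take $a=\mathcal I_\ell\tilde a$, where $\tilde a$ is any function of $(\xi,Y)$ that is supported in $|\xi|\le A/4$ and satisfies \eqref{schw}.
\end{lemma}

\begin{proof}
A direct calculation gives
\begin{align*}
e^{-i\ell\varphi}(\Box+\bar D_t)(ae^{i\ell\varphi})={}&i\ell\big[-2\lambda\partial_t+2\lambda\delta\partial_x-2\phi_y\partial_y-\phi_{yy}+\bar D_t\varphi\big]a+(\ell^2\mathcal E-\partial_y^2)a\\
&+i\ell\big[2\phi_x(\gamma\partial_x-(1+\delta)\partial_t)+\gamma\phi_{xx}\big]a+(\Box+\partial_y^2+\bar D_t)a.
\end{align*}
Let $a\in\cA^m$ and multiply by $\varrho/\lambda$. The second line is then in $\cA^{m+1}$, because $\phi_x\in\lambda\cO^2$, $\varrho\partial_x$ preserves the order, and $\lambda^{-1}\nabla$ raises it. In the first line we use \eqref{phase}, \eqref{eikonal}, and $\varrho(\lambda^{-1}\bar D_t\varphi-\kappa)\in\cO^1$, which follows from Lemma \ref{gain}. We have $(\lambda w_0^2)^{-1}=\delta\sigma'$, and $\varrho\sigma'$ and $\varrho w_0'/w_0$ are tame. Modulo $\cA^{m+1}$, what remains is $-2i\ell\varrho\,\mathcal La$, where
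\[
\mathcal L=\partial_t-\delta\partial_\parallel-\frac{\delta w_0'}{2w_0}-\frac\kappa2+\frac{i\delta\sigma'}{2\ell}H_\ell .
\]
Conjugation by $K(p/w_0)^{1/2}e^{i\sigma H_\ell/(2\ell)}$ turns $\mathcal L$ into $\partial_t-\delta\partial_\parallel$.

The group $e^{i\sigma H_\ell/(2\ell)}$ acts smoothly on the Schwartz space in $Y$, and $|\sigma|\le\pi/2$. It therefore preserves \eqref{schw}. We are left with $(\partial_t-\delta\partial_\parallel)\tilde a=\tilde F$, where $(p^2+x^2)^{1/2}\tilde F$ satisfies \eqref{schw}. Take
\[
\tilde a(t,x,Y)=-\frac1\delta\int_0^x\tilde F\Big(t+\frac{x-x'}\delta,x',Y\Big)\,dx'.
\]
The variable $\xi$ is constant along the path of integration, so the support in $\xi$ is preserved. Since $\int_0^1(p+x')^{-1}dx'\le C\Lambda$, we get \eqref{schw} for $j=0$. For $j\ge1$ it follows from $\delta\partial_\parallel\tilde a=\partial_t\tilde a-\tilde F$.

Set $a=\mathcal I_\ell\tilde a$. The error made by the cutoff lives where $|Y|\ge h^{-1/2}/2$. By rapid decay it gains every power of $h$, so it is in $\cA^{m+1}$. The last assertion holds because $(\partial_t-\delta\partial_\parallel)\xi=0$.
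\end{proof}

\subsection{Control on the non-radial mean flow.}
Let $\cM^m$ be the set of smooth vector fields $F$ supported in $\cC$ with $(w/p)F\in\cO^m$. Call a smooth vector field \emph{negligible} if it is supported in $\cB\cup\cC$ and has $C^N$ norm $O(R^{1/2})$. We write $\equiv$ for equality up to gradients and negligible fields. For $r\ge r_0$ we have $w\ge\eps^9$, and $p\,\eps^{-14-9N}\le R^{3/5}$. Thus, by \eqref{qN},
\begin{equation}\label{negl}
\text{a field of class }p\,\cO^{-13}\text{ supported in }(\cB\cup\cC)\cap\{r\ge r_0\}\text{ is negligible.}
\end{equation}

Consider the product of a function in $\cW^m$ and a vector field in $\cW^{m'}$, with $m,m'\ge0$. Its nonzero harmonics form an element of $\cW^{m+m'}$. Its zeroth harmonic $F$ is in $(p/w)\cO^{m+m'}$, so $F\equiv\eta_0F\in\cM^{m+m'}$. There is no zeroth harmonic if the factors have opposite parities.

The part of a force that changes the profile is
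\[
\Pi F=\frac{\langle\bx^\perp\cdot F\rangle}{r^2}\,\bx^\perp=\int_{O(2)}(\det\mathsf O)\,\mathsf O^{-1}F(\mathsf O\bx)\,d\mathsf O,
\]
where $d\mathsf O$ is the normalized Haar measure. The second formula shows that $\Pi$ preserves $\cM^m$. If $\Pi F=\Theta\bx^\perp\in\cM^m$, then $\varrho\Theta\in(p/w)\cO^m$. This is immediate for $r\ge p$. For $r\le2p$, use $\Theta(\bx)=\int_0^1s\,(\curl\Pi F)(s\bx)\,ds$.

The rest of a mean force is balanced by a small deformation of the vortex. Inverting the steady linearized Euler operator for this purpose is standard; see for instance \cite{Ga}. We need a bound that is uniform over the many scales of $\Omega$.

\begin{lemma}\label{nonradial}
Let $\Omega$ be regular, $m\ge0$, and $F\in\cM^m$ with $\Pi F=0$. There is a smooth $\psi$ supported in $\cC$, with $\langle\psi\rangle=0$, such that $W=\nabla^\perp\psi\in p\,\cO^{m-4}$ and
\[
\bar v\cdot\nabla W+W\cdot\nabla\bar v\equiv F.
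\]
\end{lemma}

\begin{proof}
We work on the disc $r<4r_0$, with polar angle $\theta$, and treat $t$ as a parameter. We have $\langle\curl F\rangle=0$. On functions with zero circular means, $\partial_\theta^{-1}$ is a weighted average of rotations, so it preserves our classes. The curl of the desired equation follows from
\begin{equation}\label{ray}
\Delta\psi-Q\psi=\mathsf H,\qquad Q=\frac{\Omega''+3\Omega'/r}{\Omega},\qquad\mathsf H=\Omega^{-1}\partial_\theta^{-1}\curl F\in\frac p\varrho\,\cO^{m-2}.
\end{equation}
Here we used $w\ge\eps\varrho$. Because $\log\Omega$ is radial and tame, both $w^2Q$ and $h^2\varrho^2Q$ are tame. Put $s=\log r$, $\mathsf u=r\Omega$ and $\psi=\mathsf u\zeta$. Then $r^2Q=\mathsf u^{-1}\partial_s^2\mathsf u-1$, and \eqref{ray} becomes
\[
\partial_s(\mathsf u^2\partial_s\zeta)+\mathsf u^2(\partial_\theta^2+1)\zeta=\mathsf u\,r^2\mathsf H.
\]

\emph{Step 1: an $L^2$ bound.} We find a solution with
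\begin{equation}\label{L2}
\|\varrho^{-1}\partial_t^i\psi\|_{L^2(ds\,d\theta)}\preceq p\,\eps^{m-2}\qquad\text{for all }i.
\end{equation}
For the angular modes $\pm1$, integrate twice from $s=-\infty$. Since $\mathsf u=(r/\varrho)(\varrho\Omega)$, we obtain in turn
\[
\mathsf u^2\partial_s\zeta\preceq p\eps^{m-2}r^3\varrho^{-2},\qquad\zeta\preceq p\eps^{m-2}r,\qquad\varrho^{-1}\psi\preceq p\eps^{m-2}r^2\varrho^{-2}.
\]
Time derivatives obey the same bounds, because $\log\Omega$ is tame. As $\|r^2\varrho^{-2}\|_{L^2(ds)}^2\le C\Lambda$, this gives \eqref{L2}.

For the other modes, work with functions whose modes $0$ and $\pm1$ vanish. Use the norm and the bilinear form
\begin{align*}
\|\zeta\|_*^2&=\int\mathsf u^2\varrho^{-2}\big((\partial_s\zeta)^2+(\partial_\theta\zeta)^2\big)\,ds\,d\theta,\\
\mathfrak b(\zeta,\zeta')&=\int\mathsf u^2\big[\partial_s\zeta\,\partial_s(\varrho^{-2}\zeta')+\varrho^{-2}(\partial_\theta\zeta\,\partial_\theta\zeta'-\zeta\zeta')\big]\,ds\,d\theta.
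\end{align*}
We have $0\le\partial_s\varrho\le\varrho$, $\ 2|\zeta\partial_s\zeta|\le\frac12(\partial_s\zeta)^2+2\zeta^2$, and $\int\zeta^2d\theta\le\frac14\int(\partial_\theta\zeta)^2d\theta$. Hence $\mathfrak b(\zeta,\zeta)\ge\frac14\|\zeta\|_*^2$. The Lax--Milgram lemma solves
\[
\mathfrak b(\zeta,\zeta')=-\int\mathsf u\,r^2\mathsf H\,\varrho^{-2}\zeta'\,ds\,d\theta\qquad\text{for all }\zeta',
\]
with $\|\zeta\|_*\le C\|r^2\mathsf H/\varrho\|_{L^2}\preceq p\eps^{m-2}$. Each time derivative of $\mathfrak b$ has norm $O(R^{-\iota})$ with respect to $\|\cdot\|_*$. Differentiating the identity in $t$ gives the same bound for all $\partial_t^i\zeta$, and \eqref{L2} follows.

By \eqref{L2}, $\partial_t^i\psi/r\in L^2(d\bx)$. The origin is therefore a removable singularity of \eqref{ray}, and $\psi$ is smooth.

\emph{Step 2: derivatives.} Fix a point with $r\le3r_0$, and rescale so that $\varrho=1$ there. For concentric discs $\mathsf B\Subset\mathsf B'$ we have
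\[
\|h\nabla\Psi\|_{L^2(\mathsf B)}\le C\|\Psi\|_{L^2(\mathsf B')}+C\|h^2\Delta\Psi\|_{L^2(\mathsf B')}.
\]
Apply this inductively to $\Psi=(hS)^j\partial_t^i\psi$, using \eqref{ray}, $[\Delta,S]=2\Delta$, and the tameness of $h^2\varrho^2Q$. In the original variables, each $\Psi$ has root mean square $\preceq\varrho p\eps^{m-2}$ on the disc of radius $\varrho/10$. On the concentric disc of radius $w/10$, its root mean square is then $\preceq\varrho p\eps^{m-3}$. Since $w^2Q$ is tame, interior elliptic estimates on this smaller disc, again by induction on $i$ and $j$, give $\psi\in\varrho p\,\cO^{m-3}$. Hence $\nabla\psi\in p\,\cO^{m-4}$.

\emph{Step 3: cutoff.} On $r\le3r_0$ we now have
\[
\bar v\cdot\nabla W+W\cdot\nabla\bar v-F=\nabla P\in(p/w)\cO^{m-4}.
\]
Integrating from the origin gives $P\in p\,\cO^{m-5}$. Replace $\psi$ and $P$ by $\eta_0\psi$ and $\eta_0P$. The error is supported in $\cC\cap\{r\ge r_0\}$ and is of class $p\,\cO^{m-13}$. It is negligible by \eqref{negl}.
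\end{proof}

\section{Spin-up in the nonlinear system}\label{s4}

In this section, we prove Proposition \ref{step}.

\subsection{The leading beam and its torque.}
The target angular velocity of the core is $\Omega_*=h/p$. By \eqref{A2}, $\Omega^-\le h\Omega_*$ for $r\le r_*$. Let
\[
\beta_1(t)=c_1\,\eta(8t/\tau)\,e^{-(\Lambda t/\tau)^2},\qquad\beta=\beta_1^2,\qquad\bar\beta(t)=\int_{-\infty}^t\beta,
\]
where $c_1>0$ is chosen so that $\int_\R\beta=h^{-13}$. Then $\beta_1\in\cO^0$. The cutoff acts only where $\beta$ is $O(R^\infty)$, so
\begin{equation}\label{beta}
|\partial_t^i\beta|\le C_i\Lambda^{3i}\beta+O(R^\infty),\qquad\beta\le C\Lambda^3\bar\beta+O(R^\infty).
\end{equation}
The second bound follows by integrating the first with $i=1$. Define
\begin{gather*}
a^0=\mathcal I_1\Big[2^{-1/2}\beta_1(\xi/\delta)\,\eta(Y)\,(1+hY/\delta)^{1/2}\Big]\in\cA^0,\\
b^0=2\operatorname{Re}(a^0e^{i\varphi}),\qquad\hat b^0=2\operatorname{Re}(ia^0e^{i\varphi}),\qquad I=2|a^0|^2 .
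\end{gather*}
The intensity $I$ is the zeroth harmonic of $(b^0)^2$. On the line $x=0$ it equals
\[
I_0(t,y)=\beta(t)\,\eta(y/p)^2\,(1+\Omega_*y/\delta).
\]
The last factor is the offset of the beam. Let $\fm(r)=r^{-2}\langle y^2\eta(y/p)^2\rangle$. This function is positive and equals $1/2$ for $r\le p$. For $r\ge4p$,
\[
\fm=\frac1\pi\Big(\frac pr\Big)^3\int\frac{Y^2\eta(Y)^2}{(1-p^2Y^2/r^2)^{1/2}}\,dY .
\]
Therefore
\begin{equation}\label{mm}
\fm\approx(p/\varrho)^3,\qquad|\nabla^j\fm|\le C_j\varrho^{-j}\fm.
\end{equation}

\begin{lemma}[Torque]\label{torque}
If $\Omega$ is regular, then
\begin{equation}\label{t1}
\Pi(\eta_0I\mu e_1)\in-\eta_z\beta\fm\,(\Omega_*-\Omega)\bx^\perp+\cM^1.
\end{equation}
If $\Omega'$ is radial and $v'=\Omega'\bx^\perp\in(p/w)\cO^m$ is supported in $r\le2r_0$, then
\begin{equation}\label{t2}
\Pi(\eta_0Iv_1'e_1)\in\beta\fm\,v'+\cM^{m+1}.
\end{equation}
\end{lemma}

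\begin{proof}
We first show that
\begin{equation}\label{Idiff}
\eta_0I-\eta_zI_0=\frac pw\,\frac{\eps\varrho}w\,I_1,\qquad(1+y^2/w^2)I_1\in\cO^0.
\end{equation}
The term $(\eta_0-\eta_z)I$ has this form because $\eps\varrho\approx w$ for $r\ge z$. For $r\le2z$ we have $w\approx p$, $K=e^{-x/2}$, $\xi/\delta=t+x/\delta$ and $w_0/p=(1+x^2/z^2)^{1/2}$. There $I$ is a function of $(t,x/z,y/p)$, whose derivatives in these variables are all $\preceq1$ and decay rapidly in $y/p$. Taylor's formula in $x/z=\eps x/p$ gives the required form for $\eta_z(I-I_0)$.

The circular average of $(1+y^2/w^2)^{-1}$ is at most $Cw/\varrho$. The averaging formula for $\Pi$ and \eqref{Idiff} thus give
\[
\Pi\big((\eta_0I-\eta_zI_0)Fe_1\big)\in\cM^{m+1}\qquad\text{for every scalar }F\in\cO^m.
\]
So we may replace $\eta_0I$ by $\eta_zI_0$ in both claims. On $\cC$ we have $\mu=\delta-\Omega y$, $v_1'=-\Omega'y$ and $\bx^\perp\cdot e_1=-y$. Odd functions of $y$ have zero circular average, so
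\[
\langle yI_0(\delta-\Omega y)\rangle=r^2\beta\fm\,(\Omega_*-\Omega),\qquad\langle y^2I_0\rangle=r^2\beta\fm.
\]
The first identity gives \eqref{t1}. The second gives \eqref{t2}, since $(1-\eta_z)\beta\fm\in\cO^3$ by \eqref{mm}.
\end{proof}

Formula \eqref{t1} says that the beam relaxes the profile toward $\Omega_*$. Accordingly we set
\begin{equation}\label{Om0}
\Omega^0=\Omega^-+\eta_z\,(\Omega_*-\Omega^-)\big(1-e^{-\bar\beta\fm}\big).
\end{equation}

\begin{lemma}\label{lead}
The profile $\Omega^0$ is regular, and $\Omega^-\le\Omega^0\le\min(h/p,2h^{-4}/r)$ for $r\le r_*$. We have $\Omega^0\ge\Omega_*/2$ when $t\ge\tau/2$ and $r\le Rh^{-2}$. Moreover,
\begin{equation}\label{leadeq}
\big[\partial_t\Omega^0-\eta_z\beta\fm(\Omega_*-\Omega^0)\big]\bx^\perp\in\cM^1.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathsf e=1-e^{-\bar\beta\fm}\approx\min(1,\bar\beta\fm)$. Clearly $\Omega^-\le\Omega^0\le\Omega_*$. By \eqref{mm},
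\[
r\,\Omega_*\mathsf e\le Ch\,\frac rp\min\big(1,h^{-13}(p/r)^3\big)\le Ch^{-10/3}\le h^{-4}.
\]
For $r\le Rh^{-2}=ph^{-4}\le z$ and $t\ge\tau/2$, we have $\bar\beta\fm\ge h^{-1}/C\ge1$, which gives the lower bound.

By \eqref{beta} and \eqref{mm}, $|\cD\mathsf e|\le C\Lambda^C\mathsf e+O(R^\infty)$ for every product $\cD$ of the fields \eqref{fields}, with $C$ depending on $\cD$. Also $\Omega_*\mathsf e\le2\Omega^0$ for $r\le2z$. This is clear for $r\le z$, and for $z\le r\le2z$ we have $\Omega_*\mathsf e\le Ch^{-12}\eps^2/z\le\Omega^-$. Hence $|\cD\Omega^0|\le C\Lambda^C\Omega^0$, and $\log\Omega^0$ is tame.

The bracket in \eqref{leadeq} vanishes outside $z\le r\le2z$. In this annulus both of its terms contain the factor $\fm\in\cO^3$, while $\Omega_*\bx^\perp\in\cO^{-1}$.
\end{proof}

\begin{lemma}[Control on the radial flow]\label{radial}
Let $\Pi F\in\cM^m$. The solution $v'=\Omega'\bx^\perp$ of
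\[
\partial_tv'+\beta\fm\,v'=-\Pi F,\qquad v'=0\ \text{ for }t\le-\tau/2,
\]
satisfies $\varrho\Omega'\in(p/w)\cO^m$, and $\partial_t\Omega'$ is supported in $\cC$.
\end{lemma}

\begin{proof}
The function $\Psi=(w\varrho/p)\Omega'$ solves $\partial_t\Psi+\beta\fm\Psi\in\cO^m$. Since $\beta\fm\ge0$, any solution of $\partial_t\Psi+\beta\fm\Psi=F_1+\beta\fm F_2$ with zero data satisfies $|\Psi|\le\sup|F_1|+\sup|F_2|$ on our time interval. The fields \eqref{fields} commute with $\partial_t$. By \eqref{beta} and \eqref{mm}, $|\cD(\beta\fm)|\le C\Lambda^C\beta\fm+C$. Induction on the number of fields gives $\Psi\in\cO^m$, with the same exponent $d$ as the source. The claim about the support is clear.
\end{proof}

\subsection{Correction to high order.}
A \emph{state} consists of $b$, $\chi$ and $v=\bar v+W+\tilde v$, where $\bar v$ is associated with a profile $\Omega=\Omega^0+\Omega^1$, subject to the following conditions.
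\begin{itemize}
\item $\Omega^1$ is radial and vanishes for $t\le-\tau/2$. Its time derivative is supported in $\cC$, and $\varrho\Omega^1\in(p/w)\cO^1$.
\item $W=\nabla^\perp\psi\in p\,\cO^{-4}$, where $\psi$ is supported in $\cC$ and $\langle\psi\rangle=0$.
\item $\tilde v=\nabla^\perp\tilde\psi$ with $\tilde\psi\in\lambda^{-2}\cW^0_\ev$. Also $b\in b^0+\cW^1_\od$ and $\chi\in\lambda^{-1}\cW^0_\od$.
\end{itemize}
In every state $\Omega^1/\Omega^0\in\cO^1$. By \eqref{qN}, $\Omega$ is then regular, and
\begin{equation}\label{close}
|\Omega/\Omega^0-1|\le h\qquad(r\le r_*).
\end{equation}
The errors of a state are
\begin{gather*}
\cR^{\rm w}=\lambda^{-1}\varrho\,(\Box+D_t)b,\qquad\cR^{\rm o}=\lambda^{-1}(\Delta_\lambda\chi+D_tb),\\
\cR^{\rm f}=\partial_tv+v\cdot\nabla v-b\nabla\chi.
\end{gather*}
The state has \emph{order} $m\ge1$ if $\cR^{\rm w},\cR^{\rm o}\in\cW^m_\od$ and
\begin{equation}\label{order}
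\cR^{\rm f}\equiv\tilde F+F,\qquad\tilde F\in\cW^m_\ev,\qquad F\in\cM^{\max(m-4,0)},\qquad\Pi F\in\cM^m.
\end{equation}
For $m\le4$ we also require $W=0$.

\begin{proposition}\label{orders}
There is a state of each order $m$ with $1\le m\le m_*:=1000(N+1)^2$.
\end{proposition}

\begin{proof}
We first pass from order $m$ to order $m+1$. Note that $W\in\cO^{36}$ and $\tilde v\in\cW^{40}_\ev$. So \eqref{fast} and \eqref{waveeq} may be used on odd harmonics with $D_t$ in place of $\bar D_t$, up to errors in $\cW^{m+1}_\od$. After each correction we keep the same names for the unknowns and the errors.

\emph{Step 1: the wave equation.} Apply Lemma \ref{wave} to each harmonic of $-\cR^{\rm w}$ with $\ell>0$, and take complex conjugates for $\ell<0$. This adds an element of $\cW^m_\od$ to $b$ and gives $\cR^{\rm w}\in\cW^{m+1}_\od$. The error $\cR^{\rm o}$ stays in $\cW^m_\od$.

\emph{Step 2: Ohm's law.} Write $\cR^{\rm o}=\sum a_\ell e^{i\ell\varphi}$. Add $\lambda^{-1}\sum\ell^{-2}a_\ell e^{i\ell\varphi}$ to $\chi$ in case (N), and add $\lambda^{-1}\cR^{\rm o}$ in case (P). By \eqref{fast}, now $\cR^{\rm o}\in\cW^{m+1}_\od$. Up to a negligible field, Steps 1 and 2 change $b\nabla\chi$ by an element of $\cW^m_\ev+\cM^m$. So \eqref{order} still holds.

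\emph{Step 3: the radial flow.} Take $v'=\Omega'\bx^\perp$ from Lemma \ref{radial}. Add $\Omega'$ to $\Omega$, and add $\chi'=\lambda^{-1}v_1'\hat b^0$ to $\chi$. By \eqref{radialflow}, the errors change only in $\cC$, apart from a gradient. There $\varrho\in\cO^8$, so $\cR^{\rm w}$ changes by $\varrho\lambda^{-1}v'\cdot\nabla b\in\cW^{m+8}_\od$. By \eqref{fast}, modulo $\cW^{m+1}_\od$,
\[
\lambda^{-1}v'\cdot\nabla b=v_1'\hat b^0,\qquad\lambda^{-1}\Delta_\lambda\chi'=-v_1'\hat b^0,\qquad\nabla\chi'=-v_1'b^0e_1.
\]
Hence $\cR^{\rm o}$ stays in $\cW^{m+1}_\od$. The terms $v'\cdot\nabla\tilde v$ and $\tilde v\cdot\nabla v'$ are in $\cW^m_\ev$. Up to gradients, negligible fields and $\cW^m_\ev+\cM^{m+1}$, the change in $\cR^{\rm f}$ is
\[
\big[\partial_tv'+\eta_0Iv_1'e_1\big]+\big[v'\cdot\nabla W+W\cdot\nabla v'\big].
\]
The first bracket is in $\cM^m$. By \eqref{t2}, its image under $\Pi$ is $-\Pi F$ modulo $\cM^{m+1}$. The second bracket is zero if $m\le4$, and is in $\cM^{m-4}$ in general. It is annihilated by $\Pi$, because $v'$ is invariant under rotations and $\langle\psi\rangle=0$. Thus \eqref{order} holds, and now $\Pi F\in\cM^{m+1}$.

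\emph{Step 4: the non-radial flow.} If $m\le3$, there is nothing to do. If $m\ge4$, apply Lemma \ref{nonradial} to $\Pi F-F\in\cM^{m-4}$. Add the resulting field $W'\in p\,\cO^{m-8}\subset p\,\cO^{-4}$ to $W$. The new mean errors are
\[
\partial_tW'\in\frac pw\,w\,\cO^{m-8},\qquad W\cdot\nabla W'+W'\cdot\nabla(W+W')\in\frac pw\,p\,\cO^{m-12}.
\]
Both are in $\cM^{m+1}$, since $w\in\cO^9$ on $\cC$ and $p\in\cO^{40}$. The interactions of $W'$ with $b$ and $\tilde v$ change the three errors by elements of $\cW^{m+1}$ of the right parity. So now $F\in\cM^{m+1}$.

\emph{Step 5: the oscillating flow.} Write $\tilde F=\sum(F_{\ell,1}e_1+F_{\ell,2}e_2)e^{i\ell\varphi}$ and set
\[
\tilde\psi'=\lambda^{-2}\sum_\ell\frac{F_{\ell,2}}{\ell^2\mu}\,e^{i\ell\varphi},\qquad P'=\lambda^{-1}\sum_\ell\frac{F_{\ell,1}}{i\ell}\,e^{i\ell\varphi}.
\]
By Lemma \ref{gain}, $\tilde\psi'\in\lambda^{-2}\cW^m_\ev$. Add $\tilde v'=\nabla^\perp\tilde\psi'\in\lambda^{-1}\cW^m_\ev$ to $\tilde v$. By \eqref{fast},
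\[
\bar D_t\tilde v'+\tilde F-\nabla P'\in\cW^{m+1}_\ev.
\]
Every other new term in the three errors contains a factor $\lambda^{-1}\nabla\bar v$, $\lambda^{-1}\nabla W$, $W$ or $\lambda^{-1}$, all of which are in $\cO^1$. Such terms lie in $\cW^{m+1}+\cM^{m+1}$, up to negligible fields. We have reached order $m+1$.

\emph{The state of order one.} Take $\Omega=\Omega^0$, $b=b^0$, $\chi=\lambda^{-1}\mu\hat b^0$ and $W=\tilde v=0$. Lemma \ref{wave} and \eqref{fast} give $\cR^{\rm w},\cR^{\rm o}\in\cW^1_\od$. By \eqref{radialflow}, up to gradients, negligible fields and $\cW^0_\ev+\cM^1$, the error $\cR^{\rm f}$ is
\[
\partial_t\Omega^0\,\bx^\perp+\eta_0I\mu e_1\in\cM^0.
\]
Its image under $\Pi$ is in $\cM^1$, by \eqref{t1} and \eqref{leadeq}. Step 5 with $m=0$ now gives a state of order one.
\end{proof}

\subsection{Conclusion.}
\begin{proof}[Proof of Proposition \ref{step}]
Take a state of order $m_*$, and let $V=W+\tilde v$. Then $|V|\le1$. By \eqref{qN}, an element of $\cW^m$ or $\cM^m$ has $C^j$ norm $O(\eps^{m-1}R^{-2j})$. Also $\eps^{m_*}=R^{25(N+1)}$. Hence $\|b\|_{C^N}=O(R^{-2N-1})$, the functions $(\Box+D_t)b$ and $\Delta_\lambda\chi+D_tb$ are $O(R^{20N})$ in $C^N$, and $\cR^{\rm f}$ is a gradient plus a negligible field $f$. Taking the curl gives the vorticity equation in (iii). Three adjustments remain.

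\emph{Mean of $b$.} Repeated use of \eqref{fast} writes $b=\partial_x\tilde b+b''$ with $\tilde b\in\lambda^{-1}\cW^0$ and $b''\in\cW^{m_*}$. We discard $b''$ and add $b''\nabla\chi$ to $f$. The preceding bounds persist, and now $\int b\,dX=0$.

\emph{Switching on.} For $t\le-4\tau$, every amplitude carries the factor $K\le e^{-\Lambda^2}=O(R^\infty)$. Multiply $b,\chi,\tilde\psi$ by a function of $t/\tau$ that vanishes near $t=-5\tau$ and equals $1$ for $t\ge-9\tau/2$. For $t\le-4\tau$, the two electromagnetic errors are $O(R^\infty)$ in $C^N$. On the same interval the vorticity equation holds with the force
\[
\bar D_t\tilde v+\tilde v\cdot\nabla v-b\nabla\chi,
\]
which is also $O(R^\infty)$ in $C^N$. On $[-9\tau/2,-4\tau]$ this force and $f$ have the same curl. We join them by a partition of unity in time, at the cost of a factor $C\Lambda^N$ in $\|f\|_{C^N}$.

\emph{The new profile.} The function $e=\log(\Omega(\tau,\cdot)/\Omega^-)$, extended by zero outside $r\le2r_0$, is radial and tame. Take $e^\flat$ from Lemma \ref{smooth}, and set $\Omega^+=\Omega^-\exp(e^\flat)$. The difference $\Omega^+-\Omega(\tau,\cdot)$ is supported in $r\le4r_0$ and is $O(R^\infty)$ in $C^N$. We interpolate smoothly from $\Omega(\tau,\cdot)$ to $\Omega^+$ during $(4\tau,5\tau)$, when the beam is far from the center. By \eqref{radialflow}, this adds a term of size $O(R^\infty)$ to $f$.

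Properties (i)--(iii) now hold for small $R$. The supports in (ii) follow from \eqref{path}, \eqref{later} and the definitions of $\cB$ and $\cC$.

It remains to check that $\Omega^+$ is $(p,q+1)$-admissible; note that $p=R^{1+2/q}$. The new parameters are
\[
h_+=p^{1/(q+1)}=h^{1+1/(q+1)}\le h/2,\qquad\Lambda_+=(1+2/q)\Lambda.
\]
By \eqref{close}, $|\Omega^+/\Omega^0(\tau,\cdot)-1|\le2h$ for $r\le r_*$.

For \eqref{A1}, note that $ph_+^{-2}\ge R$. If $r\le Rh^{-2}$, Lemma \ref{lead} gives
\[
\Omega^+\ge\frac{\Omega_*}4=\frac1{4hR}\ge2\,\uO(R).
\]
If $r\ge Rh^{-2}$, then $\Omega^+\ge(1-2h)(1+\Lambda^{-1})\uO(r)\ge(1+\Lambda_+^{-1})\uO(r)$, since $h\ll(q\Lambda)^{-1}$. Both bounds imply \eqref{A1}, because $\uO$ decreases.

For $r\ge4r_0$ we have $\Omega^+=\Omega^-$, and the new conditions \eqref{A2} and \eqref{A3} are weaker than the old ones. Let $r\le4r_0$. Lemma \ref{lead} gives $\Omega^+\le2h/p\le1/p$ and $r\Omega^+\le4h^{-4}\le h_+^{-4}\le1/r$, which is \eqref{A2}. Finally $r+R\le h_+$, so
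\[
|\nabla^j\log\Omega^+|\le M_j\big(h(r+R)\big)^{-j}+M_j'\big(h_+(r+p)\big)^{-j}\le M_j\big(h_+(r+p)\big)^{-j},
\]
because $h_+\le h/2$ and $M_j\ge2M_j'$. This is \eqref{A3}.
\end{proof}

\section{Appendix: Smoothing of the profile}

Each step uses more derivatives of the profile than it returns. As in Nash's scheme \cite{Na}, we repair this by smoothing. The notation is that of Section \ref{s3}, with $h_+=h^{1+1/(q+1)}$.

\begin{lemma}\label{smooth}
There are absolute constants $M_j'$ with the following property. Let $e(\bx)$ be radial, tame and supported in $r\le2r_0$. For small $R$, there is a smooth radial $e^\flat$ supported in $r\le4r_0$ such that
\[
\|e-e^\flat\|_{C^N}=O(R^\infty),\qquad|\nabla^je^\flat|\le M_j'\big(h_+(r+p)\big)^{-j}\quad\text{for all }j\ge1.
\]
\end{lemma}

\begin{proof}
Since $e$ is radial and tame,
\begin{equation}\label{ebound}
|\nabla^je|\le C_{j,\iota}R^{-\iota}(h\varrho)^{-j}.
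\end{equation}
Here we use the field $hS$ for $r\ge p$, and $w\nabla$ for $r\le p$. The ratio $h_+/h$ is a fixed positive power of $R$. So for small $R$ we have $|e|\le1/h_+$ and $|\nabla e|\le1/(h_+\varrho)$. Treating the cases $|\zeta|\le1/(2h_+)$ and $|\zeta|\ge1/(2h_+)$ separately, we deduce
\begin{equation}\label{lip}
|e(\bx-h_+\varrho(\bx)\zeta)-e(\bx)|\le4|\zeta|\qquad(\zeta\in\R^2).
\end{equation}

Fix a real radial Schwartz function $\mathsf k$ of integral one whose moments of positive order all vanish. Put
\[
e^\sharp(\bx)=\int\mathsf k(\zeta)\,e(\bx-h_+\varrho(\bx)\zeta)\,d\zeta=\int\mathsf K(\bx,\bx')\,e(\bx')\,d\bx',\qquad e^\flat=\eta\Big(\frac r{2r_0}\Big)e^\sharp.
\]
The kernel has integral one in $\bx'$. With $\zeta=(\bx-\bx')/(h_+\varrho)$, it satisfies
\[
|\nabla_\bx^j\mathsf K|\le C_j(h_+\varrho)^{-2-j}(1+|\zeta|)^{-4},
\]
where the $C_j$ are absolute. By \eqref{lip}, $|\nabla^je^\sharp|\le C_j(h_+\varrho)^{-j}$ for $j\ge1$, again with absolute constants. Also $|e^\sharp|\le C/h_+$. Leibniz' rule gives the stated bounds on $e^\flat$.

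Next, expand $e$ to order $j$ about $\bx$ in the region $|\zeta|\le1/(2h_+)$. The vanishing moments, \eqref{ebound} and the decay of $\mathsf k$ give
\[
|e^\sharp-e|\le C_{j,\iota}R^{-\iota}(h_+/h)^j+O(R^\infty)\qquad\text{for every }j.
\]
The cutoff equals $1$ on the support of $e$, so $e^\flat-e=O(R^\infty)$ uniformly. Its $C^{2N}$ norm is bounded by a fixed power of $1/R$. Interpolation gives the bound in $C^N$.
\end{proof}

\end{document}
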